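\documentclass{amsart}
\usepackage{amsmath, amssymb}
\usepackage{enumerate}
\usepackage{hyperref}
\usepackage{fullpage}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{hyp}[thm]{Hypothesis}
\newtheorem{notn}[thm]{Notation}

\def\RR{\mathbb{R}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\SL{\mathrm{SL}}
\def\Sp{\mathrm{Sp}}
\def\fa{\mathfrak{a}}
\def\ff{\mathfrak{f}}
\def\fg{\mathfrak{g}}
\def\mcC{\mathcal{C}}
\def\mcF{\mathcal{F}}
\def\mcU{\mathcal{U}}
\newcommand{\ov}{\overline}
\newcommand{\mbar}{\overline{m}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}

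\begin{document}
\title{On Minimal Sets and Locally Finite Measures for the Diagonal Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ denote the space of unimodular lattices in $\RR^n$, where $n \geq 3$,
and let $A$ be the full group of positive diagonal matrices in $\SL_n(\RR)$.
We write down lattices whose $A$-orbit closures are minimal sets that lie in no
orbit of any proper closed subgroup of $\SL_n(\RR)$. Thus Margulis's conjecture
on orbit closures fails on $X$ even for minimal sets. Each of these sets is
noncompact and carries a unique invariant Radon measure up to scalars. This
measure is infinite, and it vanishes on every orbit of every proper closed
subgroup. We then show that there are uncountably many ergodic $A$-invariant
Radon measures that have the last two properties and have full support in $X$.
\end{abstract}
\maketitle

\section{Introduction}

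Let $G = \SL_n(\RR)$ with $n \geq 3$, let $X = G/\SL_n(\ZZ)$ be the space of
unimodular lattices in $\RR^n$, and let $A \subset G$ be the group of all
diagonal matrices with positive entries. The work \cite{CSD55} of
J.~W.~S. Cassels and H.~P.~F. Swinnerton-Dyer on products of linear forms led to
the conjecture that every bounded $A$-orbit in $X$ is compact. Its counterpart
for measures, due to A.~Katok and R.~Spatzier \cite{KS96} and to G.~Margulis
\cite{Mar00}, predicts that every ergodic $A$-invariant probability measure on
$X$ is homogeneous. This is known for measures of positive entropy \cite{EKL06};
see \cite{Lin21} for a survey. In this paper we study what happens when compact
invariant sets are replaced by closed ones, and probability measures by Radon
(that is, locally finite) measures.

For a unipotent flow on $X$, passing to Radon measures gives nothing new, since
S.~G. Dani \cite{Dan79} showed that an ergodic one is necessarily finite. For
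$A$ there are infinite examples. The simplest is the invariant measure on the
divergent orbit $A\ZZ^n$; such orbits and their measures are studied in
\cite{TW03} and \cite{DS20}. Others live on closed orbits of block diagonal
subgroups, where a block of size two brings with it all of the flexibility of the
geodesic flow. These examples have an algebraic source, and the following
questions ask whether that is always so. By a \emph{minimal set} we mean a
nonempty closed $A$-invariant set in which every $A$-orbit is dense.
\begin{enumerate}[(I)]
\item
Does every minimal set in $X$ lie in a closed orbit of a proper closed subgroup
of $G$?
\item
Is every ergodic $A$-invariant Radon measure on $X$ either a multiple of the Haar
measure, or carried by an orbit of a proper closed subgroup of $G$?
\end{enumerate}
As far as we know, both have been open for every $n \geq 3$. We answer both in
the negative.

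Question (I) has some history. Margulis conjectured in \cite{Mar00} that an orbit
closure is either homogeneous or contained in a closed orbit of a subgroup on
which the action has a one-parameter factor (the precise statement is reproduced
in \cite[Conjecture 1]{Mau10}). Since $X$ itself is not minimal, this predicts a
positive answer to (I). The conjecture is known to fail for general orbits.
F.~Maucourant \cite{Mau10} gave counterexamples for certain proper subgroups of
$A$ when $n \geq 6$, and G.~Tomanov \cite{Tom13} gave counterexamples on Hilbert
modular spaces. The recent preprint \cite{IBO26} constructs bounded
counterexamples in $\Sp_{2m}(\RR)/\Sp_{2m}(\ZZ)$, and in $X$ for subgroups of $A$
of each dimension from $2$ to $n-2$. For the full group $A$ acting on $X$, there
are the counterexamples of U.~Shapira \cite{Sha11} and of E.~Lindenstrauss and
Shapira \cite{LS12}. Those orbits accumulate only on finitely many closed orbits
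of proper subgroups, so they yield neither new minimal sets nor new invariant
Radon measures.

Our first result (Theorem \ref{thm:minimal} and Corollary \ref{cor:many})
provides, for each $n \geq 3$, continuum many pairwise disjoint closed
$A$-invariant sets $Z \subset X$ with the following properties:
\begin{enumerate}[(a)]
\item
$Z$ is minimal and noncompact, it has Hausdorff dimension $n-1$, and $A$ acts
freely on it;
\item
up to scalars, $Z$ carries exactly one nonzero $A$-invariant Radon measure $\mu$,
and $\mu$ is ergodic and infinite; and
\item
every orbit of every proper closed subgroup of $G$ is $\mu$-null, and $Z$ is
disjoint from every closed orbit of a proper closed subgroup that contains $A$.
\end{enumerate}
The sets are explicit. For instance, when $n = 3$ one may put $N_k = 2^{32^k}$
for $k \geq 1$ and take for $Z$ the closure of the $A$-orbit of
\begin{equation} \label{eq:example}
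\begin{pmatrix} 1 & \xi & \zeta \\ 0 & 1 & \eta \\ 0 & 0 & 1 \end{pmatrix} \ZZ^3,
\qquad
\xi = \sum_{k \text{ odd}} \frac{1}{N_k}, \quad
\eta = \sum_{l \text{ even}} \frac{1}{N_l}, \quad
\zeta = \sum_{\substack{k \text{ odd},\ l \text{ even} \\ l < k}} \frac{1}{N_k N_l}.
\end{equation}

Our second result (Theorem \ref{thm:full}) shows that one cannot rescue (II) by
asking for a large support. There are uncountably many pairwise nonproportional
ergodic $A$-invariant Radon measures on $X$ that have full support, are singular
with respect to the Haar measure, and vanish on every orbit of every proper
closed subgroup.

Here is the idea of the construction. Let $x$ be a lattice commensurable with
$\ZZ^n$, so that its orbit is divergent, and let $x'$ be the image of $x$ under an
elementary matrix with off-diagonal entry $1/N$. If $N$ is large and sufficiently
divisible, then a wall parallel to the kernel of the relevant root cuts $A$ into
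two halves. On one half the orbit of $x'$ follows that of $x$, and on the other it
follows a mirror image of that orbit. The whole wall lies far out in the cusp. So,
within any fixed compact set, we see two copies of the old orbit and nothing else.
Since $x'$ is again commensurable with $\ZZ^n$, we may repeat the operation with
a \emph{different} root. Each step takes place in one copy of $\SL_2(\RR)$, but if
we cycle through the simple roots, then no proper subgroup accounts for the limit.

For $n = 2$ this operation is the folding lemma for continued fractions, which
goes back to M.~Mend\`es France \cite{MF73}; see also \cite{PS92}. Cutting $A$
along a single wall is the mechanism behind the examples in
\cite{Sha11, LS12, Tom13}. Compact orbits whose visible part consists of several
pieces close to $A\ZZ^n$ appear in \cite{Sha17}, and O.~N. Solan and Y.~Yifrach
\cite{SY23} glue pieces of orbits to obtain nonergodic limits of compact orbits.
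The category argument in our last section follows a pattern that is familiar from
the work of K.~Sigmund \cite{Sig70}. What we add is the observation that folds
along different roots can be iterated indefinitely without creating any
uncontrolled returns to a compact set.

\textbf{A few remarks on finiteness.}
All of our minimal sets are unbounded, and all of our measures are infinite. We
therefore prove nothing about the two conjectures in the first paragraph, nor
about Littlewood's conjecture. Our results show that the hypotheses of
boundedness and of finite mass in those two conjectures cannot be weakened to
minimality and to local finiteness, even if one allows arbitrary exceptions
inside orbits of proper subgroups. The infinite mass is built into the method:
each fold only doubles the time spent in a compact set, while it enlarges the
relevant region of $A$ by a much greater factor.

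\textbf{Structure of the paper.}
After fixing notation (\S\ref{basic notation}) and discussing rational lattices
(\S\ref{rational lattices}), we prove a quantitative folding lemma in
\S\ref{folding}. The set $Z$ is defined in \S\ref{set up} and the measure $\mu$
in \S\ref{limit measure}. In \S\ref{relating} we show that every orbit in $Z$
equidistributes to $\mu$, once it is suitably normalized. A general lemma about
orbits of subgroups is proved in \S\ref{subgroups}, and properties (a)--(c) are
deduced in \S\ref{main result 1}. Measures of full support are the subject of
\S\ref{full support}. The only outside results that we need are Mahler's
compactness criterion, the mean ergodic theorem, Baire's theorem, and the
ergodicity of the Haar measure under $A$.

\section{Minimal sets in the space of lattices}

\subsection{Basic notation} \label{basic notation}
Fix $n \geq 3$. Implied constants depend only on $n$ unless we say otherwise.
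Write $\fg$ and $\fa$ for the Lie algebras of $G$ and $A$. For
$a = \diag(a_1, \dots, a_n) \in A$, put $|a| = \max_{i,j} a_i/a_j$, so that
$|ab| \leq |a|\,|b|$ and $|a^{-1}| = |a|$. For $R > 1$, let
\[
B(R) = \{ a \in A : |a| \leq R \}.
\]
In logarithmic coordinates, $B(R)$ is the dilate by $\log R$ of a fixed symmetric
convex polytope. Fix a Haar measure $da$ on $A$. Then $\vol B(R)$ is a constant
multiple of $(\log R)^{n-1}$.

For $i \neq j$, let $u_{ij}(t) = 1 + tE_{ij}$, where $E_{ij}$ is a matrix unit.
Let $w_{ij} \in G$ send $e_j$ to $e_i$ and $e_i$ to $-e_j$, and fix the other
standard basis vectors. Let $W$ be the group of signed permutation matrices of
determinant one. It is generated by $w_{12}, w_{23}, \dots, w_{n-1,n}$, it
normalizes $A$ and preserves $da$, and it permutes the root spaces $\RR E_{ij}$
transitively.

The Hilbert--Schmidt norm on $\fg$ defines a right-invariant Riemannian metric on
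$G$, and hence a metric $\dist$ on $X$. Let $\sys(x)$ be the length of a shortest
nonzero vector of $x \in X$. We will use the following facts without comment.
\begin{itemize}
\item
We have $\dist(u_{ij}(t)x, x) \leq |t|$ for all $x \in X$.
\item
An element $g \in G$ acts on $X$ with Lipschitz constant at most $\|\Ad g\|$.
Thus $a \in A$ is $|a|$-Lipschitz, and $W$ acts by isometries.
\item
The function $\log \sys$ is $1$-Lipschitz and $W$-invariant.
\item
For $\rho > 0$, the set $X(\rho) = \{x : \sys(x) \geq \rho\}$ is compact, by
Mahler's criterion. In particular, closed balls in $X$ are compact.
\end{itemize}

A \emph{test function} is a real-valued, compactly supported Lipschitz function
on $X$. Convergence of Radon measures always means vague convergence, which may
be checked on test functions. An $A$-invariant Radon measure $\nu$ is
\emph{ergodic} if every Borel set that is $A$-invariant up to null sets is null or
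conull. Equivalently, every $A$-invariant Radon measure $\nu' \leq \nu$ is a
multiple of $\nu$.

\subsection{Rational lattices} \label{rational lattices}

\begin{df}
Let $D$ be a positive integer. Say that $x \in X$ has \emph{level $D$} if
$D\ZZ^n \subset x \subset D^{-1}\ZZ^n$. Say that $x$ is \emph{rational} if it has
some level.
\end{df}

A lattice of level $D$ also has level $D'$ for every positive multiple $D'$ of
$D$. The rational lattices form the dense subset $\SL_n(\QQ)\ZZ^n$ of $X$.

\begin{lm} \label{lm:level}
Suppose that $x$ has level $D$, and let $i \neq j$.
\begin{enumerate}[(i)]
\item
If $a \in A$ and $ax \in X(\rho)$, then $|a| \leq (D/\rho)^n$.
\item
For $s \in W$, the lattice $sx$ has level $D$. For a positive integer $N$, the
lattice $u_{ij}(1/N)x$ has level $DN$.
\item
If $N \in D^2\ZZ$, then $u_{ij}(N)x = x$.
\end{enumerate}
\end{lm}

\begin{proof}
The lattice $ax$ contains each $Da_le_l$, so $a_l \geq \rho/D$ for all $l$. Since
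$\det a = 1$, we get
\[
a_p/a_q = \Bigl(a_q \prod_{l \neq p} a_l\Bigr)^{-1} \leq (D/\rho)^n
\]
for all $p$ and $q$, which is (i). Part (ii) holds because the matrices
$s^{\pm 1}$ and $Nu_{ij}(\pm 1/N)$ are integral. In (iii) we have
$NE_{ij}x \subset (N/D)\ZZ^n \subset D\ZZ^n \subset x$, so that both
$u_{ij}(N)$ and its inverse map $x$ into itself.
\end{proof}

\begin{notn}
Let $x$ be rational. By Lemma \ref{lm:level}(i), the map $a \mapsto ax$ is
proper. Hence $Ax$ is closed, and the formulas
\[
m_x(f) = \int_A f(ax)\, da, \qquad
\mbar_x = \frac{1}{\# W} \sum_{s \in W} m_{sx}
\]
define $A$-invariant Radon measures of infinite total mass. We have
$m_{sx}(f) = m_x(f \circ s)$ for $s \in W$. In particular, $\mbar_x$ is
$W$-invariant, and $\mbar_{sx} = \mbar_x$.
\end{notn}

\subsection{Folding a divergent orbit} \label{folding}

\begin{lm} \label{lm:fold}
Let $i \neq j$, let $N$ be a positive rational number, and let $x$ be a rational
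lattice. Put
\[
x' = u_{ij}(1/N)\,x, \qquad y = w_{ij}\,u_{ji}(N)\,x.
\]
Let $D$ be a common level for $x$ and $y$. Suppose that $0 < \rho \leq 1$ and
$(eD/\rho)^n \leq R < N$.
\begin{enumerate}[(i)]
\item
Every point of $Ax' \cap X(\rho)$ lies within $R/N$ of a point of $Ax \cup Ay$.
\item
For every test function $f$ supported in $X(\rho)$,
\[
|m_{x'}(f) - m_x(f) - m_y(f)| \leq 2 \Lip(f) \vol B(R) \cdot R/N.
\]
\end{enumerate}
\end{lm}

\begin{proof}
Let $d \in A$ have $i$-th entry $1/N$, $j$-th entry $N$, and all other diagonal
entries $1$. The identity
\[
\begin{pmatrix} 1 & 1/N \\ 0 & 1 \end{pmatrix}
=
\begin{pmatrix} 1/N & 0 \\ 0 & N \end{pmatrix}
\begin{pmatrix} 1 & 0 \\ 1/N & 1 \end{pmatrix}
\begin{pmatrix} 0 & 1 \\ -1 & 0 \end{pmatrix}
\begin{pmatrix} 1 & 0 \\ N & 1 \end{pmatrix}
\]
shows that $x' = d\,u_{ji}(1/N)\,y$. Write $\alpha(a) = a_i/a_j$. For $a \in A$
and $b = ad$, we thus have $\alpha(b) = \alpha(a)/N^2$ and
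\begin{equation} \label{eq:two halves}
ax' = u_{ij}\Bigl(\frac{\alpha(a)}{N}\Bigr)\,ax
    = u_{ji}\Bigl(\frac{1}{N\alpha(b)}\Bigr)\,by.
\end{equation}

First consider the half $A_1 = \{a : \alpha(a) \leq N\}$ of $A$, which contains
$B(R)$. For $a \in A_1$, Equation \eqref{eq:two halves} gives
$\dist(ax', ax) \leq \alpha(a)/N \leq 1$. So if either of $ax'$ and $ax$ lies in
$X(\rho)$, then $ax \in X(\rho/e)$. By Lemma \ref{lm:level}(i), this forces
$a \in B(R)$, and then $\dist(ax', ax) \leq R/N$. This proves (i) for the points
$ax'$ with $a \in A_1$. It also shows that $f(ax') = 0$ for
$a \in A_1 \smallsetminus B(R)$. Since $f(ax) = 0$ for all $a \notin B(R)$, we
obtain
\[
\Bigl| \int_{A_1} f(ax')\,da - m_x(f) \Bigr|
\leq \int_{B(R)} |f(ax') - f(ax)|\,da
\leq \Lip(f) \vol B(R) \cdot R/N.
\]

As $a$ runs over $A \smallsetminus A_1$, the element $b = ad$ runs over the set
$A_2 = \{b : \alpha(b) > 1/N\}$, which also contains $B(R)$. For $b \in A_2$,
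Equation \eqref{eq:two halves} gives $\dist(ax', by) \leq 1/(N\alpha(b)) < 1$, and
this bound is at most $R/N$ when $b \in B(R)$. The previous paragraph therefore
applies with $(A_2, b, y)$ in place of $(A_1, a, x)$. Combining the two halves
gives both assertions.
\end{proof}

\subsection{The set up} \label{set up}
For the rest of this section we fix data as follows.

\begin{hyp} \label{hyp:data}
The lattice $x_0$ has level $D_0 \geq 2$. For each $k \geq 1$, the integer $N_k$
is a positive multiple of $D_{k-1}^{10n}$, and $D_k = D_{k-1}N_k$.
\end{hyp}

Since $D_k \geq D_{k-1}^{10n}$, we have
\begin{equation} \label{eq:growth}
2^k = o(\log D_k), \qquad\text{and}\qquad
\sum_{l \geq k} D_l^{-c} \leq 2D_k^{-c} \quad \text{for all $c \geq 1$}.
\end{equation}
For $k \geq 1$, let $i \in \{1, \dots, n-1\}$ be congruent to $k$ modulo $n-1$,
and put
\[
x_k = u_{i,i+1}(1/N_k)\,x_{k-1}, \qquad w_k = w_{i,i+1}.
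\]
By Lemma \ref{lm:level}(ii), $x_k$ has level $D_k$. As
$\dist(x_{k+1}, x_k) \leq D_k^{-10n}$, the lattices $x_k$ converge to a lattice
$x_\infty$, and
\begin{equation} \label{eq:x infinity}
\dist(x_\infty, x_k) \leq 2D_k^{-10n}.
\end{equation}

\begin{notn}
Let $S_k = \bigcup_{s \in W} Asx_k$, a closed subset of $X$. Let $Z$ be the set of
points $z \in X$ such that every neighborhood of $z$ meets $S_k$ for infinitely
many $k$. Then $Z$ is closed, is invariant under $A$ and $W$, and contains
$x_\infty$.
\end{notn}

\begin{cor} \label{cor:step}
Suppose that $0 < \rho \leq 1$ and $D_k \geq e/\rho$.
\begin{enumerate}[(i)]
\item
Every point of $S_{k+1} \cap X(\rho)$ lies within $D_k^{-8n}$ of a point of $S_k$.
\item
For every $s \in W$ and every test function $f$ supported in $X(\rho)$,
\[
m_{sx_{k+1}}(f) = m_{sx_k}(f) + m_{sw_{k+1}x_k}(f) + O\bigl(\Lip(f)\, D_k^{-7n}\bigr).
\]
\end{enumerate}
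\end{cor}

\begin{proof}
Apply Lemma \ref{lm:fold} with $x = x_k$, $N = N_{k+1}$, $D = D_k$ and
$R = D_k^{2n}$. By Lemma \ref{lm:level}(iii) we have $y = w_{k+1}x_k$, which has
level $D_k$. Moreover, $R/N \leq D_k^{-8n}$ and $\vol B(R) = O(D_k^n)$. Part (i)
follows since $W$ acts by isometries and preserves $X(\rho)$. For (ii), use the
test function $f \circ s$.
\end{proof}

\subsection{The limit measure} \label{limit measure}

\begin{pro} \label{pro:measure}
There is a nonzero Radon measure $\mu$ on $X$ such that
$2^{-k}m_{sx_k} \rightarrow \mu$ for every $s \in W$. It is invariant under $A$
and $W$, and $\supp \mu \subset Z$. If $f$ is a test function supported in
$X(\rho)$, where $0 < \rho \leq 1$, and if $D_k \geq e/\rho$, then
\begin{equation} \label{eq:rate}
\mu(f) = 2^{-k}\,\mbar_{x_k}(f) + O\bigl(\Lip(f)\, D_k^{-7n}\bigr).
\end{equation}
\end{pro}

\begin{proof}
Fix such an $f$, and define $\varphi_k \in \ell^2(W)$ by
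$\varphi_k(s) = 2^{-k}m_{sx_k}(f)$. Let $P_k$ be the operator on $\ell^2(W)$ given
by $(P_k\varphi)(s) = \frac12\bigl(\varphi(s) + \varphi(sw_k)\bigr)$. By Corollary
\ref{cor:step}(ii),
\begin{equation} \label{eq:recursion}
\varphi_{k+1} = P_{k+1}\varphi_k + O\bigl(\Lip(f)\, D_k^{-7n}\bigr)
\end{equation}
whenever $D_k \geq e/\rho$. Each $P_k$ fixes the constant functions and preserves
the mean of a function. The mean of $\varphi_k$ is $2^{-k}\,\mbar_{x_k}(f)$. By
\eqref{eq:recursion} and \eqref{eq:growth}, these means converge to a number
$\mu(f)$ that satisfies \eqref{eq:rate}.

Let $\psi_k$ be $\varphi_k$ minus its mean. We claim that $\psi_k \rightarrow 0$.
Each $P_k$ has norm at most one, and $\|P_k\varphi\| = \|\varphi\|$ only if
$\varphi$ is invariant under right translation by $w_k$, in which case
$P_k\varphi = \varphi$. Any $n-1$ consecutive elements of the sequence $(w_k)$
generate $W$. So a product $P_{k+n-1} \cdots P_{k+1}$ strictly decreases the norm
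of every nonzero function of mean zero. There are finitely many such products, and
$\ell^2(W)$ is finite dimensional, so they all have norm at most some $\theta < 1$
on the functions of mean zero. Now \eqref{eq:recursion} gives
$\|\psi_{k+n-1}\| \leq \theta\|\psi_k\| + o(1)$, and the claim follows.

Thus $2^{-k}m_{sx_k}(f) \rightarrow \mu(f)$ for every $s \in W$ and every test
function $f$. It follows that $\mu$ is a Radon measure, that it is invariant under
$A$ and $W$, and that its support lies in $Z$.

To see that $\mu \neq 0$, choose a test function $f \geq 0$ that is at least $1$
on a neighborhood of the finite set $Wx_\infty$. Since
$x_k \rightarrow x_\infty$, there is some $c > 0$ such that
$\mbar_{x_k}(f) \geq c$ for all large $k$. As $D_k^{-7n} = o(2^{-k})$, Equation
\eqref{eq:rate} with $k$ large gives $\mu(f) > 0$.
\end{proof}

\subsection{Relating orbits in $Z$ with divergent orbits} \label{relating}

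\begin{lm} \label{lm:near}
Let $0 < \rho \leq 1$, let $z \in Z$ satisfy $\sys(z) > \rho$, and suppose that
$D_k \geq e^2/\rho$. Then there are $b_k \in B(D_k^{2n})$ and $s_k \in W$ such that
\[
\dist(z, b_ks_kx_k) \leq 2D_k^{-8n}.
\]
\end{lm}

\begin{proof}
There are points $z_l \in S_l \cap X(\rho)$ with $l > k$ that are as close to $z$
as we like. Starting from one of them, we choose $z_m \in S_m$ for
$m = l-1, \dots, k$ in turn, with $\dist(z_{m+1}, z_m) \leq D_m^{-8n}$. This is
possible by Corollary \ref{cor:step}(i), applied with $\rho/e$ in place of $\rho$.
Indeed, by \eqref{eq:growth} the total distance traveled never exceeds
$2D_k^{-8n} < 1$, so every $z_m$ lies in $X(\rho/e)$.

Letting $z_l$ tend to $z$, we get $\dist(z, S_k) \leq 2D_k^{-8n}$. Since $S_k$ is
closed, this distance is attained at some point $b_ks_kx_k$. That point lies in
$X(\rho/e)$, so Lemma \ref{lm:level}(i) gives
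$|b_k| \leq (eD_k/\rho)^n \leq D_k^{2n}$.
\end{proof}

\begin{notn}
Put $B_k = B(D_k^{4n})$. For a test function $f$ and $z \in X$, put
\[
M_kf(z) = 2^{-k} \int_{B_k} f(az)\,da.
\]
\end{notn}

\begin{pro} \label{pro:equidistribution}
For every test function $f$, the functions $M_kf$ converge to the constant
$\mu(f)$, uniformly on compact subsets of $Z$.
\end{pro}

\begin{proof}
Let $K \subset Z$ be compact. Choose $\rho \in (0,1]$ such that $\sys > \rho$ on
$K \cup \supp f$, and suppose that $D_k \geq e^2/\rho$. Given $z \in K$, let
$z_k = b_ks_kx_k$ be as in Lemma \ref{lm:near}. If $f(az_k) \neq 0$, then
$|ab_k| \leq D_k^{2n}$ by Lemma \ref{lm:level}(i), and so $a \in B_k$. Therefore
\[
M_kf(z_k) = 2^{-k}m_{s_kx_k}(f).
\]
Since $W$ is finite, Proposition \ref{pro:measure} shows that this tends to
$\mu(f)$, uniformly in $z \in K$. On the other hand, the elements of $B_k$ are
$D_k^{4n}$-Lipschitz, so that
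\[
|M_kf(z) - M_kf(z_k)| \leq \vol(B_k) \Lip(f) \cdot 2D_k^{-4n},
\]
which tends to zero.
\end{proof}

\subsection{Orbits of subgroups} \label{subgroups}
The next lemma does not depend on Hypothesis \ref{hyp:data}, and we will use it
again in \S\ref{full support}.

\begin{lm} \label{lm:subgroups}
Let $\nu$ be a nonzero ergodic $A$-invariant Radon measure on $X$. Suppose that
$\nu$ is $W$-invariant and that every $A$-orbit is $\nu$-null. Then every orbit of
every proper closed subgroup of $G$ is $\nu$-null.
\end{lm}

\begin{proof}
Orbits of closed subgroups are $\sigma$-compact, and hence Borel. We first note
that if $F_1$ and $F_2$ are closed subgroups, then the intersection of an
$F_1$-orbit with an $F_2$-orbit is a countable union of $(F_1 \cap F_2)$-orbits.
Indeed, if $p$ lies in the intersection, then the intersection is the union of the
sets $(F_1 \cap F_2\gamma)p$, where $\gamma$ runs over the countable stabilizer of
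$p$ in $G$. Each $F_1 \cap F_2\gamma$ is either empty or of the form
$(F_1 \cap F_2)h$.

Among the closed subgroups of $G$ that have an orbit of positive measure, choose
one, $F$, of least dimension. Let $\ff$ be its Lie algebra and $Fz$ such an orbit.
Since $G$ is connected, it is enough to show that $\ff = \fg$. For $g \in G$, the
set $gFz$ is an orbit of $gFg^{-1}$. So the previous paragraph and the choice of
$F$ give
\begin{equation} \label{eq:normalizes}
\nu(gFz \cap Fz) > 0 \quad \Longrightarrow \quad \Ad(g)\ff = \ff.
\end{equation}

Choose a compact set $E \subset Fz$ of positive measure. The action of $A$ on
$L^1(\nu)$ is strongly continuous, so $\nu(aE \cap E) > 0$ for all $a \in A$ near
the identity. By \eqref{eq:normalizes}, $\ff$ is stable under $\Ad(A)$. Now let
$s \in W$. The set $sFz$ has positive measure, so by ergodicity
$\nu(asFz \cap Fz) > 0$ for some $a \in A$. Hence $\ff$ is stable under $\Ad(as)$,
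and so under $\Ad(s)$.

Being stable under $\Ad(A)$, the algebra $\ff$ is the sum of $\ff \cap \fa$ and
some root spaces. If it contained no root space, then the identity component of
$F$ would lie in $A$. In that case $Fz$ would be covered by countably many
$A$-orbits, and would be null. So $\ff$ contains a root space. Being stable under
$\Ad(W)$, it contains all of them, and they generate $\fg$.
\end{proof}

\subsection{The main result on minimal sets} \label{main result 1}

\begin{thm} \label{thm:minimal}
Assume Hypothesis \ref{hyp:data}.
\begin{enumerate}[(i)]
\item
The set $Z$ is minimal, and $Z = \ov{Ax_\infty} = \supp \mu$.
\item
Every $A$-invariant Radon measure supported in $Z$ is a multiple of $\mu$. In
particular, $\mu$ is ergodic.
\item
The measure $\mu$ is infinite, the set $Z$ is noncompact, and $A$ acts freely on
$Z$.
\item
Every orbit of every proper closed subgroup of $G$ is $\mu$-null. In particular,
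no such orbit contains $Z$. If $F$ is a proper closed subgroup containing $A$,
then every closed $F$-orbit is disjoint from $Z$.
\item
The set $Z$ has Hausdorff dimension $n-1$.
\end{enumerate}
\end{thm}

\begin{proof}
\emph{Proof of (i).}
Let $z \in Z$, and for large $k$ let $b_k$ and $s_k$ be as in Lemma \ref{lm:near}.
Since $b_k^{\pm 1}$ is $D_k^{2n}$-Lipschitz, Equation \eqref{eq:x infinity} gives
\[
\dist(z, b_ks_kx_\infty) \leq 4D_k^{-8n}, \qquad
\dist(b_k^{-1}z, s_kx_\infty) \leq 4D_k^{-6n}.
\]
Some $s \in W$ equals $s_k$ for infinitely many $k$. For this $s$ we get
\begin{equation} \label{eq:closures}
\ov{Az} = \ov{Asx_\infty} = s\,\ov{Ax_\infty}.
\end{equation}
Taking $z$ in the nonempty set $\supp \mu$, we find that $\supp \mu$ contains one
$W$-translate of $\ov{Ax_\infty}$. As $\mu$ is $W$-invariant, it contains all of
them, and so $\supp \mu = Z$ by \eqref{eq:closures}. By Proposition
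\ref{pro:equidistribution}, the orbit of any point of $Z$ meets every open set of
positive $\mu$-measure. Hence this orbit is dense in $Z$.

\emph{Proof of (ii).}
Let $\nu$ be such a measure, and let $f$ and $g$ be test functions. Since $\nu$ is
$A$-invariant and $B_k = B_k^{-1}$, Fubini's theorem gives
\[
\int g \cdot M_kf \, d\nu = \int f \cdot M_kg \, d\nu.
\]
By Proposition \ref{pro:equidistribution}, in the limit this becomes
$\mu(f)\nu(g) = \mu(g)\nu(f)$. Fixing $g$ with $\mu(g) \neq 0$, we see that $\nu$
is a multiple of $\mu$.

\emph{Proof of (iii).}
By Proposition \ref{pro:equidistribution} and \eqref{eq:growth}, for every
$z \in Z$ and every test function $f$,
\begin{equation} \label{eq:sparse}
\int_{B_k} f(az)\,da = 2^k\bigl(\mu(f) + o(1)\bigr) = o(\log D_k).
\end{equation}
In particular, the averages $\vol(B_k)^{-1}\int_{B_k} f(az)\,da$ tend to zero at
every point of $Z$. If $\mu$ were finite, then by (ii) and the mean ergodic
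theorem they would tend to $\mu(f)/\mu(X)$ in $L^2(\mu)$. This is impossible when
$\mu(f) \neq 0$. So $\mu$ is infinite, and its support $Z$ cannot be compact.

Suppose that some $a_0 \neq 1$ in $A$ fixes a point $z \in Z$. Choose a bounded
neighborhood $O$ of the identity in $A$ whose translates $Oa_0^m$ ($m \in \ZZ$)
are pairwise disjoint, and a test function $f \geq 0$ that is at least $1$ on
$Oz$. For some $c > 0$ and all large $k$, the set $B_k$ contains at least
$c \log D_k$ of these translates. This contradicts \eqref{eq:sparse}.

\emph{Proof of (iv).}
Suppose that $\mu(Az) > 0$ for some $z$, which must lie in $Z$. Since $\mu$ is
ergodic and $z$ has trivial stabilizer, $\mu$ is the image of a Haar measure on
$A$ under $a \mapsto az$. Then $\int_A f(az)\,da$ is finite for every test
function $f \geq 0$. But \eqref{eq:sparse} shows that this integral is infinite
when $\mu(f) > 0$. So every $A$-orbit is null, and Lemma \ref{lm:subgroups} gives
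the first assertion. A closed orbit of a group $F \supset A$ is a closed
$A$-invariant set. If it met $Z$, then by (i) it would contain $Z$, and so it
would not be null.

\emph{Proof of (v).}
Fix $\rho \in (0,1]$, and put $\delta_k = 2D_k^{-8n}$. By Lemma \ref{lm:near},
for large $k$ every point of $Z \cap \{\sys > \rho\}$ lies within $\delta_k$ of
$\bigcup_{s \in W} B(D_k^{2n})sx_k$. The maps $H \mapsto \exp(H)sx_k$ from $\fa$
to $X$ are $1$-Lipschitz. So $Z \cap \{\sys > \rho\}$ is covered by
$O\bigl((\delta_k^{-1} \log D_k)^{n-1}\bigr)$ balls of radius $2\delta_k$, and its
Hausdorff dimension is at most $n-1$. The same bound follows for $Z$. Equality
holds because $Z$ contains an $A$-orbit.
\end{proof}

\begin{cor} \label{cor:many}
The union of the minimal sets furnished by Theorem \ref{thm:minimal} is dense in
$X$, and continuum many of these sets are pairwise disjoint.
\end{cor}

\begin{proof}
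We may take $x_0$ to be any rational lattice and $D_0$ to be as large as we like.
So the first assertion follows from \eqref{eq:x infinity}.

For a real number $\beta \geq 10n+1$, take $x_0 = \ZZ^n$, $D_0 = 2$ and
$N_k = 2^{\lfloor \beta^k \rfloor}$. Then
\[
10n \log_2 D_{k-1} \leq 10n\,(1 + \beta + \dots + \beta^{k-1}) \leq \beta^k.
\]
The left-hand side is an integer, so Hypothesis \ref{hyp:data} holds. Let
$Z_\beta$ be the resulting minimal set. Let $z \in Z_\beta$, and let $f \geq 0$ be
a test function with $f(z) > 0$, so that $\mu(f) > 0$. We have
$\log\log D_k = k \log \beta + O(1)$. Since $\int_{B(R)} f(az)\,da$ is
nondecreasing in $R$, Equation \eqref{eq:sparse} gives
\[
\lim_{R \rightarrow \infty}
\frac{\log \int_{B(R)} f(az)\,da}{\log\log R} = \frac{\log 2}{\log \beta}.
\]
Thus $z$ determines $\beta$, and the sets $Z_\beta$ are pairwise disjoint.
\end{proof}

The lattice \eqref{eq:example} is the point $x_\infty$ for $n = 3$ and
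$\beta = 32$.

\section{Some ergodic measures of full support} \label{full support}

\subsection{A cone of measures}
The Radon measures on $X$, with the vague topology, form a Polish space. For each
open set $O \subset X$, the function $\nu \mapsto \nu(O)$ is lower semicontinuous
on this space.

\begin{notn}
Call a measure \emph{basic} if it has the form $c\,\mbar_x$, with $c > 0$ and $x$
rational. Let $\mcC$ be the closure of the set of basic measures.
\end{notn}

Thus $\mcC$ is a Polish space, it is stable under multiplication by positive
scalars, and all of its elements are invariant under $A$ and $W$. We will show
that a generic element of $\mcC$ has the properties that we want.

\subsection{Enlarging the support}

\begin{lm} \label{lm:dilute}
Let $x$ be rational. For all $i \neq j$, all $t \in \QQ$, and all integers
$M \geq 0$, we have
\[
M\,\mbar_x + \mbar_{u_{ij}(t)x} \in \mcC.
\]
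\end{lm}

\begin{proof}
We use induction on $M$, the case $M = 0$ being trivial. Assume the assertion for
$M$ (and for all $i$, $j$ and $t$). Fix $i \neq j$ and $t \in \QQ$, and let $D$ be
a common level for $x$ and $u_{ji}(t)x$. Put $N = t + D^2l$, where $l$ is a large
integer. By Lemma \ref{lm:level}(iii), the lattice
\[
y = w_{ij}u_{ji}(N)x = w_{ij}u_{ji}(t)x
\]
does not depend on $l$, and it has level $D$. Lemma \ref{lm:fold}(ii) therefore
shows that $m_{u_{ij}(1/N)x} \rightarrow m_x + m_y$ as $l \rightarrow \infty$.
Averaging over $W$, we get
\[
M\,\mbar_x + \mbar_{u_{ij}(1/N)x}
\longrightarrow (M+1)\,\mbar_x + \mbar_{u_{ji}(t)x}.
\]
The left-hand side belongs to the closed set $\mcC$, and hence so does the
right-hand side. As $i$, $j$ and $t$ were arbitrary, the assertion holds for
$M+1$.
\end{proof}

\begin{cor} \label{cor:support}
For every nonempty open set $O \subset X$, the set of $\nu \in \mcC$ with
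$\nu(O) > 0$ is open and dense in $\mcC$.
\end{cor}

\begin{proof}
Openness follows from lower semicontinuity. Let $\mcU \subset \mcC$ be nonempty
and open, and let $Y \subset X$ be the closure of the union of the supports of the
measures in $\mcU$. We must show that $Y = X$.

The basic measures are dense in $\mcU$. So, by lower semicontinuity again, the
union of the supports of the basic measures in $\mcU$ is nonempty and dense in
$Y$. Let $p$ be a point of this union. Since $\mbar_{sx} = \mbar_x$ for $s \in W$,
we may write $p = ax$ with $a \in A$ and $c\,\mbar_x \in \mcU$. Let $i \neq j$ and
$t \in \QQ$. By Lemma \ref{lm:dilute}, the measure
\[
c\,\mbar_x + (c/M)\,\mbar_{u_{ij}(t)x}
\]
belongs to $\mcC$ for all $M \geq 1$, and so it belongs to $\mcU$ for large $M$.
Hence $Y$ contains the point $au_{ij}(t)x = u_{ij}(ta_i/a_j)p$. Letting $t$ and
$p$ vary and taking closures, we see that $Y$ is invariant under each group
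$u_{ij}(\RR)$. These groups generate $G$, so $Y = X$.
\end{proof}

\subsection{Ergodicity}

\begin{lm} \label{lm:ergodic}
The ergodic measures form a dense $G_\delta$ subset of $\mcC$.
\end{lm}

\begin{proof}
Each measure $\mu$ of Proposition \ref{pro:measure} is the limit of the basic
measures $2^{-k}\,\mbar_{x_k}$, so it belongs to $\mcC$. It is ergodic by Theorem
\ref{thm:minimal}(ii). Given a rational lattice $x$, carry out the construction
with $x_0 = x$, and let $D_0$ tend to infinity through the levels of $x$. By
\eqref{eq:rate} with $k = 0$, the resulting measures $\mu$ tend to $\mbar_x$. So
the ergodic measures are dense in $\mcC$.

Fix a countable set $\mcF$ of test functions that separates Radon measures. For
$f, g \in \mcF$ and $q \geq 1$, let $\mcC(f,g,q)$ be the set of $\nu \in \mcC$ for
which there is an $A$-invariant Radon measure $\nu' \leq \nu$ with
\[
|\nu'(f)\nu(g) - \nu'(g)\nu(f)| \geq 1/q.
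\]
The nonergodic elements of $\mcC$ form the union of the countably many sets
$\mcC(f,g,q)$ with $q$ an integer. So it is enough to show that each of these sets
is closed. Suppose that $\nu_l \rightarrow \nu$ with $\nu_l \in \mcC(f,g,q)$, and
choose corresponding measures $\nu_l' \leq \nu_l$. The $\nu_l'$ are uniformly
bounded on each compact set, so some subsequence converges. Its limit is
$A$-invariant, is dominated by $\nu$, and satisfies the displayed inequality.
\end{proof}

\subsection{The main result on measures}

\begin{thm} \label{thm:full}
There is a dense $G_\delta$ subset of $\mcC$ each of whose elements $\nu$ has the
following properties:
\begin{enumerate}[(i)]
\item
$\nu$ is an ergodic $A$-invariant Radon measure with $\supp \nu = X$;
\item
$\nu$ is infinite, and is singular with respect to the Haar measure on $X$; and
\item
every orbit of every proper closed subgroup of $G$ is $\nu$-null.
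\end{enumerate}
This subset contains uncountably many pairwise nonproportional measures.
\end{thm}

\begin{proof}
For each integer $q$, the set of $\nu \in \mcC$ with $\nu(X) > q$ is open. It
contains every basic measure, so it is dense. Combine this with Lemma
\ref{lm:ergodic}, and with Corollary \ref{cor:support} applied to a countable base
of open sets. By Baire's theorem, the infinite ergodic measures of full support
form a dense $G_\delta$ subset $\mcC'$ of $\mcC$. Let $\nu \in \mcC'$.

The absolutely continuous part of $\nu$ is $A$-invariant. Since the Haar measure
is ergodic, this part is a multiple of the Haar measure, and so it is finite.
Since $\nu$ is ergodic, it is also a multiple of the infinite measure $\nu$. Hence
it is zero, which gives (ii).

By Lemma \ref{lm:subgroups}, to prove (iii) we need only show that every
$A$-orbit is null. Suppose that $\nu(Az) > 0$, and let $A_z$ be the stabilizer of
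$z$ in $A$. By ergodicity, $\nu$ is the image of a Haar measure on $A/A_z$ under
the orbit map. We claim that this map is proper. Fix a compact neighborhood $O$ of
the identity in $A$. If the claim failed, then we could find a compact set
$K \subset X$ and infinitely many points $p_l \in Az \cap K$ with the sets $Op_l$
pairwise disjoint. These sets have equal positive measure and lie in the compact
set $OK$, contradicting the local finiteness of $\nu$. So the claim holds, and
$Az$ is closed. Then $X = \supp \nu = Az$, which is impossible for reasons of
dimension.

Finally, for $\nu \in \mcC'$ the ray $\RR_{\geq 0}\,\nu$ is closed in $\mcC$. It
contains no basic measure, because basic measures do not have full support. So it
is nowhere dense, and by Baire's theorem countably many such rays cannot cover
$\mcC'$.
\end{proof}

\end{document}
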